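\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\X}{\mathsf x}
\newcommand{\Y}{\mathsf y}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

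\begin{document}

\title[Non-uniqueness at a single corner]
{Non-uniqueness for the two-dimensional Euler flows on domains with a single obtuse corner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Euler equations, without force, in a bounded simply connected domain with a corner of angle $\theta$. For $\pi/2<\theta<\pi$ we construct a continuous initial vorticity, supported near the corner, from which two different Yudovich solutions emanate. Nothing is assumed about the rest of the boundary. The same holds for $\pi<\theta<2\pi$ if the domain is symmetric with respect to the corner. It follows that Yudovich's uniqueness theorem is valid in a convex polygon if and only if the polygon has no obtuse angle.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded simply connected domain, and let $G_\Omega>0$ be the Green function of $-\Delta$ in $\Omega$. The vorticity of an ideal fluid in $\Omega$ obeys
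\begin{equation}\label{euler}
\omega_t+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad
\psi(x,t)=\int_\Omega G_\Omega(x,x')\omega(x',t)\,dx',
\end{equation}
where $\nabla^\perp=(\pa_2,-\pa_1)$. A \emph{Yudovich solution} with datum $\omega_0$ is a function $\omega\in L^\infty(\Omega\times(0,\infty))$ such that
\[
\int_0^\infty\!\!\int_\Omega\omega(\varphi_t+u\cdot\nabla\varphi)\,dx\,dt=-\int_\Omega\omega_0\varphi(\cdot,0)\,dx
\qquad\text{for all }\varphi\in C_c^\infty(\Omega\times[0,\infty)).
\]

Yudovich \cite{Y} proved that in a smooth domain every bounded datum has exactly one such solution. Existence was extended to convex domains by Taylor \cite{T}, and to all bounded simply connected domains by G\'erard-Varet and Lacave \cite{GL}. Uniqueness is known for piecewise smooth domains whose angles are at most $\pi/2$, by Bardos, Di Plinio and Temam \cite{BDT}, Lacave, Miot and Wang \cite{LMW}, and Di Plinio and Temam \cite{DT}. Agrawal and Nahmod \cite{AN2} obtained it for a class of rough domains without corners. For larger angles, uniqueness has been proved under restrictions on the datum. Lacave \cite{L}, Lacave and Zlato\v s \cite{LZ}, and Han and Zlato\v s \cite{HZ} assume that it is constant near the boundary. Agrawal and Nahmod \cite{AN1} assume that it is nonnegative and supported on one side of the bisector. Uniqueness for general data at an obtuse corner is stated as an open problem in \cite[Section 1.2]{LZ} and \cite[Section 1]{AN2}. The non-uniqueness theorem of Vishik \cite{V} and its recent unforced counterparts \cite{Ch,Co,HQSZ} concern unbounded vorticity.

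Itoh, Miura and Yoneda \cite{IMY} estimated the velocity near a corner by writing the Green function through a conformal map. They found that for $\theta>\pi/2$ boundary particles can reach the corner in finite time, so that the vorticity can lose continuity. In this paper we let the fluid go past the corner and return, infinitely many times, and show that this destroys uniqueness. We work with the same domains as \cite{IMY}.

\begin{defn}
We say that $\Omega$ has a \emph{corner of angle $\theta$} at $x_0\in\pa\Omega$ if $\Omega$ coincides near $x_0$ with an open sector of opening $\theta$ and vertex $x_0$. It is \emph{symmetric with respect to the corner} if it is invariant under reflection in the line bisecting this sector.
\end{defn}

Our first result concerns obtuse corners.

\begin{thm}\label{thm:obtuse}
Let $\Omega$ be a bounded simply connected domain with a corner of angle $\theta\in(\pi/2,\pi)$ at $x_0$. Then there are $\omega_0\in C(\overline\Omega)\cap C^\infty(\overline\Omega\setminus\{x_0\})$, $T>0$, and two Yudovich solutions $\omega,\tilde\omega$ with datum $\omega_0$, both continuous on $\overline\Omega\times[0,T]$, such that $\omega(t)\ne\tilde\omega(t)$ along a sequence of times $t\to0$. The datum can be taken arbitrarily small in $L^\infty$ and supported arbitrarily close to $x_0$.
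\end{thm}

\begin{cor}\label{cor:polygon}
In a convex polygon, Yudovich solutions are unique for all bounded data if and only if no angle exceeds $\pi/2$.
\end{cor}

\begin{rem}
Thus uniqueness holds in rectangles and in acute and right triangles, and it fails in every other convex polygon. Our datum changes sign and is not constant near the corner, in agreement with \cite{LZ,AN1}.
\end{rem}

We next turn to reentrant corners.

\begin{thm}\label{thm:reentrant}
The conclusion of Theorem \ref{thm:obtuse} also holds if $\pi<\theta<2\pi$ and $\Omega$ is symmetric with respect to the corner.
\end{thm}

\begin{rem}
The two theorems cover the L-shaped union of three squares, and circular sectors of every opening in $(\pi/2,2\pi)\setminus\{\pi\}$. We do not treat reentrant corners without symmetry.
\end{rem}

The proof has two parts. Let $A(t)$ be a suitable signed position of the boundary particle that starts at the corner. Each time $A$ changes sign, the nearby fluid goes around the corner and is strongly sheared. We place a chain of wave packets there. The shear allows each packet to switch on the next larger one, and the chain has two stable states, which give the two solutions. This is a variant of the echo mechanism known from the study of shear flows; see \cite{BM,DM}.

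The main difficulty is to make $A$ oscillate as $t\to0$, since we have no force and no other singularity of the boundary at our disposal. We make $A$ follow a multiple of the flat function $e^{-\kappa t^{-5}}\sin(\pi t^{-5})$. A smooth vorticity with compact support moves analytically in time, as in Serfati \cite{Se} and Shnirelman \cite{Sh}. We therefore use infinitely many small vortex clusters, each of which cancels the error of its predecessors on a thinner complex neighborhood of the time axis. The clusters produce a large strain by the nested odd-odd structure of Bahouri and Chemin \cite{BC}, Kiselev and \v Sver\'ak \cite{KS}, and Bourgain and Li \cite{BL}. The scheme closes because a step gains a fixed power in accuracy and loses an arbitrarily small fraction of the width (Lemma \ref{lem:device}).

As for notation, $C$ and $c$ are positive constants which may depend on $\Omega$ and on the fixed parameters $\kappa,\delta,\eta,P$ below. From Lemma \ref{lem:confine} on they may also depend on the starting indices $j_0,n_0$. The constant $C_0$ depends only on $\theta$. We write $f\approx g$ if $cg\le f\le Cg$. A holomorphic function is called \emph{real} if it is real on the real axis.

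\section{Preliminaries}

Until Section 4 we assume that $x_0=0$, that the sector is $\{0<\arg x<\theta\}$, and that $\pi/2<\theta<\pi$. We identify $\R^2$ with $\C$ and put
\[
\alpha=2-2\theta/\pi\in(0,1),\qquad w=w_1+iw_2=(\theta x/\pi)^{\pi/\theta}.
\]
Then $dx=|w|^{-\alpha}dw$. With derivatives of $\psi$ taken in $w$, particles move by
\begin{equation}\label{motion}
\dot w_1=|w|^\alpha\pa_2\psi,\qquad \dot w_2=-|w|^\alpha\pa_1\psi .
\end{equation}
Let $G(w,w')=\frac1{2\pi}\log(|w-\overline{w'}|/|w-w'|)$. The following is a local form of the representation in \cite{IMY}.

\begin{lem}\label{lem:green}
Near the corner, $G_\Omega=G+G^*$, where $G^*(w,w')$ is real analytic near $(0,0)$, harmonic in each variable, and odd in $w_2$ and in $w_2'$.
\end{lem}

\begin{proof}
Map $\Omega$ conformally onto the upper half-plane, sending the corner to $0$. As a function $F(w)$, the map extends by reflection to a real univalent function near $0$. Hence
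\[
G^*(w,w')=\frac1{2\pi}\log\left|\frac{F(w)-F(\overline{w'})}{w-\overline{w'}}\cdot\frac{w-w'}{F(w)-F(w')}\right|.\qedhere
\]
\end{proof}

We set
\[
K(x')=\pa_{w_2}G_\Omega(x,x')\big|_{w=0}=\frac{w_2'}{\pi|w'|^2}+O(w_2'),\qquad a(t)=\int K\omega(t)\,dx=\pa_2\psi(0,t).
\]
We also use
\begin{equation}\label{E}
E(w,w')=(\pa_2+i\pa_1)G=\frac{w_2'}{\pi(w-w')(w-\overline{w'})},\qquad \Im E=\cG(w_1-w_1',w_2,w_2'),
\end{equation}
where, for $v>v'>0$ and $\lambda>0$,
\begin{equation}\label{fourier}
\cG(u,v,v')=\frac{-2uvv'/\pi}{(u^2+(v-v')^2)(u^2+(v+v')^2)},\qquad
\int_\R\cG e^{-i\lambda u}du=ie^{-\lambda v}\sinh\lambda v'.
\end{equation}

Next we introduce coordinates adapted to the flow around the corner. The function $\tau$ below is the analogue of the change of variable in \cite{AN2}. Let
\[
\tau(w)=\int_0^{w_1}|u+iw_2|^{-\alpha}du,\qquad
\xi_\pm=c_\alpha w_2^{1-\alpha}\pm\tau,\qquad
c_\alpha=\int_0^\infty\big(u^{-\alpha}-|u+i|^{-\alpha}\big)du,
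\]
and $c_*=2(1-\alpha)c_\alpha$. Then $dx=d\tau\,d w_2$ and $\xi_-(w_1,w_2)=\xi_+(-w_1,w_2)$. Moreover,
\begin{equation}\label{xi}
\pa_2\xi_+=\alpha w_2\int_{w_1}^\infty\frac{du}{|u+iw_2|^{\alpha+2}},\qquad
\xi_+=\frac{w_1^{1-\alpha}}{1-\alpha}+O\big(w_2^2w_1^{-1-\alpha}\big)\quad(w_1>0).
\end{equation}
Given $A\in\R$, let $\iota=\pm$ be its sign ($+$ if $A=0$). Let $W$ be the real number with $\tau(W)=A$, and put $p_\pm=\xi_\pm\mp A$. The point $W$ has $p_\pm=0$.

\begin{lem}\label{lem:geom}
Let $h>0$, $\ell=h^{1-\alpha}$ and $S=(1+|W|/h)^\alpha$. Let $w,w'$ be points of the closed half-plane with $|p_\pm|,|p_\pm'|\le C\ell$.
\begin{enumerate}
\item If $w_2\approx h$, then $|w|^\alpha\approx h^\alpha S$, $|w|^\alpha\pa_2\xi_\iota\le C$, $|w|^\alpha\pa_2\xi_{-\iota}\le CS$, and
\[
|\pa w/\pa p_\iota|\le ChS/\ell,\qquad |\pa w/\pa p_{-\iota}|+|\nabla_pw_2|\le Ch/\ell.
\]
\item As $S\to\infty$, we have $|w|=|W|(1+o(1))$ and
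$w_1-w_1'=\iota|W|^\alpha(p_\iota-p_\iota')(1+o(1))+o(h)$.
\item $|w-w'|\le ChS$. If $|w_2-w_2'|\ge ch$ and $|p_\iota-p'_\iota|\ge c\ell$, then $|w-w'|\approx hS$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $w_2\le Ch$, $\tau=A+O(\ell)$ and $|w|^{1-\alpha}\approx|\tau|+w_2^{1-\alpha}$. In particular $\iota w_1\ge-Ch$. Now (1) follows from \eqref{xi} and the identities
\[
dp_\iota=\iota|w|^{-\alpha}dw_1+\pa_2\xi_\iota\,dw_2,\qquad dp_++dp_-=c_*w_2^{-\alpha}dw_2 .
\]
Assertion (2) follows from \eqref{xi} and the mean value theorem. It gives (3) for large $S$, and (3) is clear for bounded $S$.
\end{proof}

We need two facts about complex times. Fix $0<\eta<1/100$ and $P\ge\eta^{-3}$, and write
\[
\cR(\rho)=\{t\in\C:|\Re t|<P\rho,\ |\Im t|<\rho\},\qquad \eta_l=\tfrac\pi4-l\eta,\qquad \cR_l=\cR(\eta_l).
\]
Let $M_\vt=\diag(e^\vt,e^{-\vt})$ and $\cK(z)=\frac1{2\pi}(-z_2,z_1)/(z_1^2+z_2^2)$ for $z\in\C^2$. Let $U$ be the closed unit disc or the annulus $\{1/2\le|y|\le1\}$, and let $\|\cdot\|$ be the norm of $C^{1,1/2}(U;\C^2)$. The next lemma follows the idea of \cite{Se,Sh}.

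\begin{lem}\label{lem:complex}
There is $\varrho>0$ such that, for $\vt\in\overline{\cR_1}$ and $\zeta\in C_c^\infty(\operatorname{int}U)$, the map
$Y\mapsto\int\cK(Y(\cdot)-Y(y'))\zeta(y')dy'$
is holomorphic from $\{\|Y-M_\vt\|<2\varrho\}$ to $C^{1,1/2}(U;\C^2)$, and is bounded there by $C\|\zeta\|_{C^{1/2}}$.
\end{lem}

\begin{proof}
The real linear maps $y\mapsto e^\vt y_1\pm ie^{-\vt}y_2$ are invertible for $|\Im\vt|<\pi/4$. So, for small $\varrho$, the maps $Y^\pm=Y_1\pm iY_2$ are uniformly bi-Lipschitz from $U$ into $\C$. The integral is a linear combination of the Cauchy transforms of $(\zeta/|\det DY^\pm|)\circ(Y^\pm)^{-1}$, composed with $Y^\pm$. The Schauder estimate gives the bound. A bounded map whose point evaluations are holomorphic is holomorphic.
\end{proof}

\begin{lem}\label{lem:sech}
Let $f$ be real and holomorphic near $\overline{\cR_3}$, with $|f|\le1$, and let $0<\sigma<1/2$. There is a real valued $f^\sharp\in C_c^\infty(-P,P)$ with $\|f^\sharp\|_{C^1}\le C\sigma^{-20}$ such that
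\[
\Big|f(\vt)-\int\sech(2\vt-2u)f^\sharp(u)\,du\Big|\le C\sigma\qquad(\vt\in\cR_4).
\]
\end{lem}

It is essential that the exponent $20$ does not depend on $\eta$.

\begin{proof}
Let $m=\log(1/\sigma)$, $\Lambda=4m/\eta$, and define the entire function
\[
f_1(\vt)=\int_{-P\eta_3}^{P\eta_3}f(z)\frac{\sin\Lambda(z-\vt)}{\pi(z-\vt)}e^{-m(z-\vt)^2}dz .
\]
Suppose $|\Re\vt|\le P\eta_3-P\eta/2$ and $|\Im\vt|\le\pi/4+\eta$. Split the sine into exponentials, and move the two paths to the upper and lower halves of $\pa\cR_3$. If $\vt$ is within $\eta/2$ of these paths, use the heights $\pm\eta_4$ instead. The residue, when it occurs, is $f(\vt)$. The vertical sides contribute $O(e^{2\Lambda+3m-m(P\eta/2)^2})=O(\sigma)$. On the horizontal sides the Gaussian is at most $e^{3m}$. The exponentials are at most $e^{4\eta\Lambda}$ there, and at most $e^{-\eta\Lambda}$ if $|\Im\vt|\le\eta_4$. Hence $|f_1|\le C\sigma^{-19}$ in the whole range, and $|f_1-f|\le C\sigma$ on $\cR_4$.

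Let $P'=P\eta_3-3P\eta/4$ and $f_2(\vt)=f_1(\vt)\sqrt{m/\pi}\int_{-P'}^{P'}e^{-m(\vt-u)^2}du$. For $|\Im\vt|\le1$, the factor multiplying $f_1$ is at most $\sigma^{-1}$ in modulus. It is $1+O(\sigma^{30})$ if $|\Re\vt|\le P'-6$, and $O(\sigma^{30})$ if $|\Re\vt|\ge P'+6$. Now use
\[
f_2(\vt)=\frac1{\pi i}\oint\frac{f_2(z)\,dz}{\sinh2(z-\vt)}
\]
on the boundary of $\{|\Re z|\le P'+7,\ |\Im z|\le\pi/4\}$. This gives the claim for $f^\sharp(u)=\frac2\pi\Re f_2(u+i\pi/4)$, smoothly cut off between $|u|=P'+6$ and $|u|=P'+7$.
\end{proof}

\section{The key lemmas}

\subsection*{A planar flow with a prescribed quadrupole moment}

A \emph{cluster} is a finite sum $\zeta=\sum_l\zeta_l(\cdot/r_l)$, where $\zeta_l\in C_c^\infty(\operatorname{int}U_l)$, each $U_l$ is one of the two sets $U$ above, and the sets $r_lU_l$ are disjoint. A \emph{configuration} is a map $X:\bigcup r_lU_l\to\C^2$, with norm $\|X\|=\max_l\|X(r_l\,\cdot)\|$. The Euler equations in the plane read
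\[
\dot X=\cF(X):=\int\cK(X(\cdot)-X(x'))\zeta(x')\,dx',\qquad X(0)=\mathrm{id}.
\]

\begin{lem}\label{lem:device}
Let $L$ be a sufficiently large integer, $0<\sigma\le e^{-L^2}$ and $r=\sigma^{840}$. Let $f$ be real and holomorphic on $\cR_1$, with $|f|\le1$. There is an even cluster $\zeta$ in the unit disc, with $|\zeta|\le C/L$ and $\int\zeta=0$, such that the following hold.
\begin{enumerate}
\item[(a)] The solution $X^0$ is holomorphic on $\cR_1$ and $\|X^0\|\le C$. The map $\cF$ is holomorphic and $C$-Lipschitz in the ball of radius $r^2$ about each $X^0(t)$.
\item[(b)] $Q(t):=\int\big((X^0_1)^2-(X^0_2)^2\big)\zeta\,dx=r^5\big(f(t)+O(\sigma)\big)$ for $t\in\cR_5$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $0\le\varphi_0\in C_c^\infty(1/2,1)$ with $\int\varphi_0(u)\,du/u=\pi/2$. For $v\in C_c^\infty(\R)$ put
\[
\Theta[v](y)=\sgn(y_1y_2)\,\varphi_0(|y|)\,v\big(\tfrac12\log|y_2/y_1|\big),\qquad
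\mathsf k_\vt(y)=\frac{y_1y_2}{e^{2\vt}y_1^2+e^{-2\vt}y_2^2}.
\]
Polar coordinates give, with an absolute constant $c_1>0$,
\begin{align}
\int\pa_1\cK_1(M_\vt y)\,\Theta[v]\,dy&=\int\sech^2(2\vt-2u)\,v(u)\,du,\label{id1}\\
\int\mathsf k_\vt\,\Theta[v]\,dy&=c_1\int\sech(2\vt-2u)\sech(2u)\,v(u)\,du.\label{id2}
\end{align}

\emph{Step 1: a tower which creates a strain.}
Let $\epsilon>0$. Take $0\le v_0\le1$ equal to $1$ on so long an interval that \eqref{id1} is within $\epsilon$ of $1$ on $\cR_1$. The \emph{tower} is the cluster $L^{-1}\sum_{l=0}^{L-1}\Theta[v_0](\cdot/d^l)$, where $d$ is a small constant. Write $Y_l=d^{-l}X(d^l\,\cdot)$, and consider odd configurations with $\|Y_l-M_{lt/L}\|<2\varrho$, where $t\in\cR_1$.

The contribution of level $l'$ to $\dot Y_l$ is holomorphic in $(Y_l,Y_{l'})$, and its norm is at most
\begin{equation}\label{tower}
CL^{-1}\min\{1,d^{4(l'-l)}\}.
\end{equation}
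For $l'=l$ this is Lemma \ref{lem:complex}, and only here does $C$ depend on $\epsilon$. For $l'>l$ it holds because each level has zero circulation and zero first moment. For $l'<l$ the field is odd and holomorphic near $0$, so the contribution is linear in $Y_l$ up to $O(L^{-1}d^{2(l-l')})$.

The solution commutes with the reflections in both axes, so these linear parts are diagonal. By \eqref{id1}, the quantity $z=\max_l\|Y_l-M_{lt/L}\|$ grows along rays at a rate at most $C(z+\epsilon)+C_\epsilon/L$. We fix $\epsilon$ small and take $L$ large. Then the solution is holomorphic on $\cR_1$ and $z\le\varrho/4$. Its velocity gradient at $0$ is $\dot\vt(t)\diag(1,-1)$, where $\vt(0)=0$ and $\dot\vt$ is as close to $1$ as we wish. In particular we may assume that $\vt$ is univalent, $\|M_{\vt(t)}-M_t\|\le\varrho/4$, $\vt(\cR_2)\supset\overline{\cR_3}$ and $\vt(\cR_5)\subset\cR_4$.

\emph{Step 2: the response of the tower.}
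Linearize the tower equation at this solution, in the class of odd maps. By \eqref{tower} and Cauchy's estimate, the linearization is bounded by $C$ in the norm $\sum_ld^{4l}\|Y_l\|$. Force it by the field $\frac12\sum m_{ij}(t)\pa_i\pa_j\cK$ of a quadrupole at $0$. This field depends only on $m_-=m_{11}-m_{22}$ and $m_{12}$, and its norm is at most $CL|m|$. The derivative of the moment $Q$ of the tower has norm at most $C/L$.

By symmetry this moment vanishes for the unforced tower, and also when only $m_{12}$ is present. So its linear response is $\mathcal Vm_-$, where $\mathcal V$ acts on holomorphic functions, preserves reality, and satisfies $|\mathcal Vm_-(t)|\le C\int_0^t|m_-|\,|dt'|$. A Neumann series gives $m_-^*=(1+\mathcal V)^{-1}f$, with $|m_-^*|\le C$ on $\cR_1$. Put
\[
m_+^*=2\int_0^t\dot\vt\,m_-^*\,dt',\qquad I^*=\dot\vt\,m_+^*-\tfrac12\dot m_-^* .
\]
We apply Lemma \ref{lem:sech} to $I^*\circ\vt^{-1}$ and use \eqref{id2}. This gives $\Theta=\Theta[v]$ with
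\begin{equation}\label{Theta}
\|\Theta\|_{C^1}\le C\sigma^{-20},\qquad \frac1\pi\int\mathsf k_{\vt(t)}\Theta\,dy=I^*(t)+O(\sigma)\quad(t\in\cR_5).
\end{equation}

\emph{Step 3: the core.}
Fix a smooth radial $\varphi$, supported in the open unit disc, with $\int\varphi=1$ and $\int|y|^2\varphi=0$. Write $\varphi_\lambda=\lambda^{-2}\varphi(\cdot/\lambda)$, and define $\Theta_\lambda$ likewise. Let $\lambda=\sigma^{21}$, so that $r=\lambda^{40}$, and set
\[
\phi=r^{1/2}\big(\varphi_{\lambda^2}-\varphi+\Theta_\lambda\big)+\tfrac14\,r\,m_-^*(0)\,(\pa_1^2-\pa_2^2)\varphi .
\]
This function is even, has integral zero, and satisfies $\|\phi\|_{C^1}\le Cr^{1/2}\lambda^{-6}$. Let $\zeta$ be the tower plus the \emph{core} $\phi(\cdot/r)$, and write $Y=r^{-1}X(r\,\cdot)$ on the core.

As long as $\|Y-M_t\|<\varrho$, the field of the core on the tower is that of the quadrupole $r^4m_{ij}$, where $m_{ij}=\int Y_iY_j\phi$, up to $O(e^{CL}r^6)$. So the tower deviates from Step 1 by $O(e^{CL}r^4)$, and
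\[
\dot Y=\dot\vt\diag(1,-1)Y+\int\cK(Y-Y(y'))\phi(y')\,dy'+O(e^{CL}r^2).
\]
Therefore the solution exists on $\cR_1$, and $\|Y-M_{\vt(t)}\|\le Cr^{1/2}\lambda^{-6}$. By Step 2,
\begin{equation}\label{Q}
Q=r^4(1+\mathcal V)m_-+O(e^{CL}r^6).
\end{equation}
For $m_\pm=m_{11}\pm m_{22}$, symmetrization gives, up to $O(e^{CL}r^2)$,
\[
\dot m_+=2\dot\vt m_-,\qquad \dot m_-=2\dot\vt m_+-2I,\qquad
I=\frac1{2\pi}\iint\mathsf k_0(Y(y)-Y(y'))\phi(y)\phi(y')\,dy\,dy'.
\]

In $I$ we replace $Y$ by $M_\vt$ and drop the last term of $\phi$, at the cost $O(r^{3/2}\lambda^{-18})=O(r\sigma)$. Since $\mathsf k_\vt$ is odd in each variable, only the cross term $\frac r\pi\int\mathsf k_\vt\,\Theta_\lambda*(\varphi_{\lambda^2}-\varphi)$ remains. In $L^1$ we have $\Theta_\lambda*\varphi_{\lambda^2}=\Theta_\lambda+O(\sigma)$ and $\Theta_\lambda*\varphi=O(\sigma)$. Thus \eqref{Theta} gives $I=r(I^*+O(\sigma))$ on $\cR_5$. As $m_\pm(0)=rm_\pm^*(0)$, we obtain $m_-=r(m_-^*+O(\sigma))$. Now (b) follows from \eqref{Q}.

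It remains to prove the Lipschitz bound in (a), where no symmetry is assumed. For two different pieces $l,l'$ put $\bar r=\max(r_l,r_{l'})$. The field of piece $l'$ on piece $l$ is holomorphic in a ball of radius $c\bar r$, where it is bounded by $C\|\zeta_{l'}\|_\infty r_{l'}^2/\bar r$. So its Lipschitz constant is at most $C\|\zeta_{l'}\|_\infty$. The sum over $l'$ is bounded, and Lemma \ref{lem:complex} covers $l'=l$.
\end{proof}

\subsection*{The wave packets}

Let $J_2$ be the Bessel function, and let $b_*>0$ be a maximum point of $|J_2|$. Put $\Gamma=b_*/|J_2(b_*)|>1$ and $F(b)=\Gamma|J_2(b)|$. Both $0$ and $b_*$ are fixed points of $F$ at which $F'=0$. We fix $\ve_0>0$ such that $10\Gamma^2\ve_0\le b_*/8$ and
\begin{equation}\label{stable}
|F(b')-b|\le\tfrac12|b'-b|\qquad\text{if }b\in\{0,b_*\}\text{ and }|b'-b|\le10\Gamma^2\ve_0 .
\end{equation}

Let $\kappa\ge10$ be a constant, depending only on $\alpha$, such that $\nu:=\kappa\alpha/(1-\alpha)\ge10$ and \eqref{kappa} below holds. For a large integer $n_0$ put
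\[
s(t)=n_0+t^{-5},\qquad A_*(t)=e^{-\kappa s(t)}\sin\pi s(t).
\]
For $n>n_0$ let $s(T_n)=n$ and $\Delta_n=T_n-T_{n+1}\ge cn^{-6/5}$. Define
\[
h_n=e^{-(\nu+1)n/\alpha},\quad q=\frac{h_{n+1}}{h_n},\quad
k_n=\frac{\kappa^{-\alpha/(1-\alpha)}e^{-\nu n}}{h_{n-1}},\quad
\mu_n=\frac{e^{-n}}{\Delta_n},\quad \beta_n=e^{-n/6}.
\]
Let $\ell_n$ be the geometric sequence with $\ell_n+\ell_{n+1}=2c_\alpha h_n^{1-\alpha}$. Then $k_n\ell_n\approx e^n$. For $v,v'$ near $1$ put
\[
\cI(v,v')=v^{-\alpha}\int_0^1e^{-\Lambda(u)v}\sinh(\Lambda(u)qv')\,du,\qquad
\Lambda(u)=e^{\nu u}\big((1-\alpha)\kappa\sin\pi u\big)^{-\alpha/(1-\alpha)}.
\]
The interval $[1/\kappa,2/\kappa]$ shows that $\cI(1,1)\ge q/(C_0\kappa)$. We define $\gamma_n\approx\mu_nh_n$ by
\begin{equation}\label{gamma}
c_*k_nh_n^{-\alpha}\gamma_{n+1}\Delta_{n+1}\,\cI(1,1)=\Gamma .
\end{equation}

Take $\chi,\chi_0\in C_c^\infty(1-\delta,1+\delta)$ with $0\le\chi\le1$, $\chi_0\ge0$, $\int\chi_0=1$, and $\chi=1$ near $\supp\chi_0$. Let $\iota_n=(-1)^n$. For $n>n_0$, \emph{packet $n$} is the function $\omega_n$ given, in the coordinates $\X=\xi_{\iota_n}$ and $\Y=\xi_{\iota_{n+1}}$, by
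\begin{equation}\label{packet}
\omega_n\,dx=\gamma_n\,\chi\Big(\frac\X{\ell_n}\Big)\chi_0\Big(\frac\Y{\ell_{n+1}}\Big)
\cos(k_n\X-2k_{n+1}\Y)\,\frac{d\X\,d\Y}{\ell_{n+1}} .
\end{equation}
Thus $|\omega_n|\le C\mu_n$. Note that the coordinate $\Y$ of packet $n$ is the coordinate $\X$ of packet $n+1$.

Let $B_n$ and $B_n'$ be the discs in $\Omega$ of radius $D_n=c(h_n\ell_n)^{1/2}$, centered at the points $(\X,\Y)=(\ell_n,\ell_{n+1})$ and $w=ih_n/16$ respectively. We take $c$ so small that on the doubled discs $|\xi_\pm|\le\frac32\ell_n$, and $w_2$ differs from its central value by at most a quarter of it. We then fix $\delta$ so small that $\supp\omega_n\subset B_n$ and
\begin{equation}\label{delta}
|\cI(v,v')/\cI(1,1)-1|\le\ve_0/(2\Gamma)
\end{equation}
for all values $v,v'$ of $w_2/h_n$ on the packets. We also require that changing $\xi_\pm$ by $\delta\ell_{n+1}$ changes $w_2$ on these discs by at most $h_n/100$.

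\subsection*{Prescribing the flow at the corner}

Extend $A_*'$ by zero to $t\le0$. Rotating the ray of integration shows that its Fourier transform is at most $Ce^{-\kappa n_0}\exp(-2c_2|\xi|^{5/6})$, with $c_2=c_2(\kappa)>0$. For a geometric sequence $\rho_j\to0$ of ratio at least $1/2$, let $g_j$ be the part of $A_*'$ with frequencies $|\xi|\le(c_2/\rho_j)^6$. These functions are real and entire, and for some $c_3=c_3(\kappa)>0$,
\begin{equation}\label{gj}
\sup_{|\Im t|\le\rho_{j+1}}|g_{j+1}-g_j|+\sup_\R|A_*'-g_j|\le C\exp(-c_3\rho_j^{-5}).
\end{equation}
For a large number $N$ we set
\[
\rho_j=\Big(1+\frac1{2N}\Big)^{-j/5},\quad
\sigma_j=\exp\Big(-\frac{c_3\rho_j^{-5}}{N+1}\Big),\quad
\ve_j=\sigma_j^N,\quad r_j=\sigma_j^{840},\quad L_j=\lceil\rho_j^{-2}\rceil .
\]
Then $\ve_{j+1}=\ve_j\sigma_j^{1/2}$, and the right side of \eqref{gj} is $C\ve_j\sigma_j$. Let $n(j)$ be the least integer with $\beta_{n(j)}\le r_j^6$.

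The remaining parameters are fixed in the following order. First we choose $N=N(\alpha,\kappa)$ so that $\ve_j\le h_{n(j)}^{50}$ for large $j$. Then $\eta$ is determined by $\eta_5/\eta_1=\rho_{j+1}/\rho_j$. Next we take $P\ge\eta^{-3}$ with
\begin{equation}\label{P}
32\kappa P^{-5}<c_3/(N+1).
\end{equation}
Finally we take $j_0$ large and then $n_0$ large, and we consider only $j\ge j_0$.

Let $x_j$ be the center of $B'_{n(j)}$. After a rotation $O_j$, the Hessian of $K$ at $x_j$ is $2H_j\diag(1,-1)$, with $H_j\approx D_{n(j)}^{-2}h_{n(j)}^{-1}$. \emph{Corrector $j$} is the vorticity
\begin{equation}\label{corrector}
\lambda_j\,\zeta_j\big(O_j^{-1}(x-x_j)/R_j\big),\qquad \lambda_j=\eta_1/\rho_j,\qquad \lambda_jR_j^4H_jr_j^5=\ve_j .
\end{equation}
Here $\zeta_j$ is given by Lemma \ref{lem:device} with $L_j$, $\sigma_j$ and a function $f_j$ to be chosen. The corrector is bounded by $C\rho_j$, and $R_j\le h_{n(j)}^{10}$.

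A \emph{site of level $n$} is packet $n$, with the disc $B=B_n$, or a corrector with $n(j)=n$, with the disc $B=B_n'$. Its $L^1$ norm is at most $C\beta_n^2h_n\ell_n$. A packet, rescaled to the unit disc, has $C^{1/2}$ norm at most $C\beta_n^2$. Configurations of a site are normed as for clusters, a packet being a cluster with the single piece $\overline{B_n}$.

Let $x\in\frac32B$ be of level $n$. Let $x'$ be a point of height $w_2'\approx h_m$ with $|w_2-w_2'|\ge c\max(h_n,h_m)$, for instance a point in the disc of another site of level $m$. Lemma \ref{lem:green} gives
\begin{equation}\label{Gbounds}
G_\Omega\le C\min\Big\{\frac{h_n}{h_m},\frac{h_m}{h_n}\Big\},\qquad
|G_\Omega(x,x')-w_2K(x')|\le C\min\Big\{\frac{h_n}{h_m},\frac{h_n^2}{h_m^2}\Big\}.
\end{equation}
When $x$ and $x'$ lie in the same disc, these bounds hold for the modulus of the regular part $G_\Omega+\frac1{2\pi}\log(|x-x'|/D_n)$. All these kernels are harmonic in each variable. By the Poisson formula they extend holomorphically, with comparable bounds, to complex neighborhoods of the discs of relative width $c$.

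Consider a finite family of sites which moves under its own field and possibly an external one. Each site $i$ then moves by its planar field $\cF$ plus $\nabla^\perp\Psi_i$. The function $\Psi_i$ is harmonic in $\frac32B$. It is the sum of an \emph{internal} part, generated by the family through the kernels above, and an \emph{external} part. Let $a$ be the sum of the integrals $\int K(X_i)\,\omega_i\,dx$ over the family. Summing \eqref{Gbounds} over the levels, we get
\begin{equation}\label{internal}
|\Psi_i^{\rm int}-a\,w_2|\le C\beta_n^2h_n\ell_n\qquad\text{on }\tfrac32B .
\end{equation}

Let time run along a segment $[0,t]\subset\cR(\rho_J)$, where all correctors of the family have $j\le J$. We call the motion \emph{tame} if, for every site,
\[
\int_0^t\sup_{\frac32B}|\Psi_i|\,|dt'|\le C_1\beta_nh_n\ell_n .
\]
Here $C_1$ is a fixed constant, independent of $j_0$ and $n_0$, which is large enough for the two applications of \eqref{internal} below.

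\begin{lem}\label{lem:tame}
\textup{(a)} In a tame motion, packet $n$ stays within $C\beta_nD_n$ of its initial configuration. Corrector $j$, with $n=n(j)$, has the configuration
\[
X=x_j(t)+R_jO_j\big(X_j^0(\lambda_jt)+O(\beta_n)\big),\qquad |x_j(t)-x_j|\le C\beta_nD_n .
\]
For $t\in\cR(\rho_{j+1})$ its contribution to $a$ is $\ve_j(f_j(\lambda_jt)+O(\sigma_j))$. The stream function which it induces on another disc, of level $m$, is at most $C\ve_jr_j^{-5}h_m\min\{1,h_n^2/h_m^2\}$.

\textup{(b)} Suppose that in two tame motions of the same family, the external parts differ by at most $h_nf^i(t')$ at each site $i$, where $n$ is its level. Then
\[
|a(t)-\tilde a(t)|\le C\int_0^t\sum_i\beta_n^2f^i\,|dt'| .
\]
\end{lem}

\begin{proof}
(a) For packets we use Lemma \ref{lem:complex}. For a corrector, let $x_j(t)$ follow the field $u_i=\nabla^\perp\Psi_i$. Then $R_j^{-1}O_j^{-1}(X-x_j(t))$ solves the planar equation with an error of norm $C\sup|\nabla u_i|$. The time integral of this error is $O(\beta_n)$, and $\beta_n\le r_j^6$. So Lemma \ref{lem:device}(a) and Gronwall's lemma give the formula for $X$.

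The circulation of the corrector is zero. Its first moment $m_1$ vanishes initially and is conserved by $\cF$, so that
\[
\dot m_1=\nabla u_i(x_j(t))\,m_1+O\big(\lambda_jR_j^4\sup|\nabla^2u_i|\big).
\]
Hence $|m_1|\le C\beta_n\lambda_jR_j^4/D_n$. Now let $\varphi$ be harmonic in $\frac32B$, with $|\varphi|\le1$. By Taylor's formula, the integral of $\varphi(X)$ against the corrector is
\[
\tfrac12\lambda_jR_j^4\int\nabla^2\varphi(x_j)\big(O_jX_j^0,O_jX_j^0\big)\zeta_j\,dy+O\big(\beta_n\lambda_jR_j^4D_n^{-2}\big).
\]
We apply this to $K$ and to $G_\Omega(x,\cdot)$, and use Lemma \ref{lem:device}(b), \eqref{corrector} and \eqref{Gbounds}.

(b) Let $\mathcal D=\sum_i\beta_n^2\ell_nD_n^{-1}\|X_i-\tilde X_i\|$. By Cauchy's estimate and \eqref{Gbounds}, we have $|a-\tilde a|\le C\mathcal D$, and the internal parts differ by at most $Ch_n\mathcal D$. The planar fields are invariant under translations. By (a), they are $C\rho_J^{-1}$-Lipschitz on a convex set containing both configurations. Therefore $\mathcal D$ grows at a rate at most
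\[
C\Big(\rho_J^{-1}+\sum_iD_n^{-2}\sup|\Psi_i|\Big)\mathcal D+C\sum_i\beta_n^2f^i .
\]
The time integral of the bracket is bounded, and Gronwall's lemma applies.
\end{proof}

Let $\Sigma_j$ be the family formed by the correctors $j_0,\dots,j-1$ and the packets with $\beta_n\ell_n\ge\ve_j$. Let it move with the external part $-g_j(t)w_2$, and let $a_j$ be its function $a$.

\begin{lem}\label{lem:induction}
The functions $f_j$ can be chosen so that, for all $j\ge j_0$, the motion of $\Sigma_j$ is holomorphic and tame on $\cR(\rho_j)$, and $|a_j-g_j|\le\ve_j$ there.
\end{lem}

\begin{proof}
We take $n_0$ so large that $\Sigma_{j_0}$ is empty and $|g_{j_0}|\le\ve_{j_0}$ on $\cR(\rho_{j_0})$. Assume the claim for $j$, and define $f_j$ on $\cR_1$ by
\[
f_j(\lambda_jt)=\ve_j^{-1}\big(g_j(t)-a_j(t)\big).
\]
Follow $\Sigma_{j+1}$ along a ray in $\cR(\rho_{j+1})$. All its sites have $\beta_n\ell_n\ge\ve_{j+1}$. So, by \eqref{internal}, the motion is tame as long as $|a_{j+1}-g_{j+1}|\le\ve_{j+1}$. By Lemma \ref{lem:tame}(a) it then stays well inside the region where the equation is holomorphic and \eqref{internal} holds.

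We compare the two motions of the sites of $\Sigma_j$. There are three differences in the external part.
\begin{itemize}
\item The change from $g_j$ to $g_{j+1}$ gives $f^i\le C\ve_j\sigma_j$, by \eqref{gj}.
\item The new packets have $m>n(j)$ and $\beta_m\ell_m<\ve_j$. They give $f^i\le C\sum\beta_m^2\ell_m\le C\ve_jr_j^6$, and their own contribution to $a_{j+1}$ obeys the same bound.
\item By Lemma \ref{lem:tame}(a), the new corrector gives $\sum_i\beta_n^2f^i\le C\ve_jr_j^{-5}\beta_{n(j)}^2\le C\ve_jr_j$.
\end{itemize}
Both parts of Lemma \ref{lem:tame} now yield
\[
a_{j+1}=a_j+\ve_jf_j(\lambda_jt)+O(\ve_j\sigma_j)=g_{j+1}+O(\ve_j\sigma_j).
\]
The same computation applies at $t=0$. For large $j_0$ the error is less than $\ve_{j+1}/2$, so the motion continues along the whole ray. Since $\cR(\rho_{j+1})$ is convex, it is holomorphic there.
\end{proof}

\subsection*{The approximate solutions}

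Let $\omega_0$ be the sum of all packets and correctors. Their supports are disjoint and accumulate only at the corner, and their amplitudes tend to zero. So $\omega_0$ has the regularity stated in Theorem \ref{thm:obtuse}.

For large $M$ and $b\in\{0,b_*\}$ we define $\omega^{M,b}$ as follows. We start from the sum of the sites of level at most $M$ and solve \eqref{euler}. At one time $t_M$, to be fixed later, we apply a \emph{kick}: the particle of packet $M$ with initial coordinates $(\X,\Y)$ is displaced, together with its circulation, so that $\xi_{\iota_M}$ increases by $bk_M^{-1}\sin(k_{M+1}\Y')$. Here $\Y'$ is its current coordinate $p_{\iota_{M+1}}$ defined below, which is left unchanged. This is a smooth shear whose Jacobian is close to $1$. We then continue to solve \eqref{euler}.

The vorticity is smooth and compactly supported. The classical solution exists as long as the support stays in a compact subset of $\Omega$, because there $G_\Omega$ differs from the planar kernel by a smooth function and the usual proof applies; see \cite{MB}.

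Let $A(t)$ solve $\dot A=\partial_2\psi(W,t)$ with $A(0)=0$, where $\tau(W)=A$. This is the boundary particle which starts at the corner. We use the coordinates $p_\pm=\xi_\pm\mp A(t)$, and put $S_n=(1+|W|/h_n)^\alpha$. By \eqref{motion},
\begin{equation}\label{pdot}
\dot p_\pm=\pm\big(\pa_2\psi(w)-\pa_2\psi(W)\big)-\pa_2\xi_\pm\,|w|^\alpha\pa_1\psi(w).
\end{equation}
Let $\psi_m$ be the stream function generated by packet $m$, at time $t$, through the kernel $G$. All estimates below are uniform in $M$, $b$ and $t_M$.

\begin{lem}\label{lem:confine}
There is $T_*>0$ such that $\omega^{M,b}$ exists on $[0,T_*]$, and the coordinates $p_\pm$ of a particle of level $n$ change there by at most $\delta\ell_{n+1}$. Moreover $|\dot A-a|\le C|A|$, and
\begin{equation}\label{speed}
|\dot p_\pm|\le C\ell_n\Big(h_n^\alpha S_n+\sum_m\mu_m\min\{1,h_n^\alpha S_n/h_m^\alpha\}\Big).
\end{equation}
\end{lem}

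\begin{proof}
We argue as long as the first assertion holds and $|W|$ is small.

A corrector of level $m$ lies at heights $w_2\approx h_m$. In the $w$-plane it has mass $O(h_m^{20})$ and density $O(h_m^{-\alpha})$. So its stream function has gradient $O(h_m^2)$ everywhere, and second derivatives $O(h_m)$ for $w_2\le h_m/64$. Together with Lemma \ref{lem:green}, this shows that $\psi^*=\psi-\sum_m\psi_m$ satisfies
\[
|\nabla\psi^*(w)-\nabla\psi^*(w')|\le C|w-w'|\qquad\text{for real }w'.
\]
In particular $|\pa_1\psi^*|\le Cw_2$. By Lemma \ref{lem:geom}, $\psi^*$ contributes at most $Ch_nS_n$ to \eqref{pdot}. This is the first term of \eqref{speed}.

Packet $m$ has density at most $C\mu_mh_m^{-\alpha}/S_m$ in the strip $w_2\approx h_m$. So \eqref{E} gives
\begin{equation}\label{trivial}
|\nabla\psi_m|\le C\mu_m\ell_m/S_m .
\end{equation}
This accounts for the terms $m\ge n-1$ of \eqref{speed}, since $S_m\ge cS_n$ for them.

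Let $\varphi(w')$ be the contribution to \eqref{pdot} of a unit vortex placed at a point $w'$ in the region of packet $m$. Suppose that
\begin{equation}\label{apart}
m\ne n\quad\text{and}\quad|p_\iota-p_\iota'|\ge c\max(\ell_n,\ell_m).
\end{equation}
This is true for $m\le n-2$. Then, regarding $\varphi$ as a function of $p'$, we have
\begin{equation}\label{far}
|\varphi|+\ell_m|\nabla_{p'}\varphi|\le C\frac{\ell_n}{h_m\ell_m}\min\{1,h_n^\alpha S_n/h_m^\alpha\}.
\end{equation}
Indeed, Lemma \ref{lem:geom}(3) gives $|W-w'|\approx h_mS_m$ and $|w-w'|\approx\max(h_mS_m,h_nS_n)$. By \eqref{E}, we get $|\varphi|\le Ch_mh_nS_n(h_mS_m)^{-3}$ for $m<n$, and $|\varphi|\le C/h_m$ for $m>n$. Each term of $\varphi$ is $w_2'$ times a function varying on a scale at least $ch_mS_m$. So Lemma \ref{lem:geom}(1) gives the bound for the gradient.

This proves \eqref{speed}. Its right side is at most $C\ell_n$, and $|\dot A|\le C$, so the argument closes on a fixed interval. The kick changes $p_\pm$ by only $O(e^{-M}\ell_M)$.

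Finally, $\dot A-a=\pa_2\psi(W)-\pa_2\psi(0)$. If $h_m\le|W|$, packet $m$ contributes $O(\mu_m\ell_m)$ to this difference, by \eqref{trivial}. Otherwise it contributes $O(\mu_m|W|h_m^{-\alpha})$, by \eqref{E}. Both are $O(\mu_m|A|)$, and $\psi^*$ contributes $O(|W|)$.
\end{proof}

\begin{lem}\label{lem:clock}
Let $T$ be small and $\cE=e^{-\kappa s(T)}\ge\ell_M$. Then $|\dot A-A_*'|\le C\cE$ on $[0,T]$.
\end{lem}

\begin{proof}
Choose $J$ with $P\rho_{J+1}\le T<P\rho_J$. Since $\ell_{n(J)}\le C\sigma_J$, condition \eqref{P} gives $\ve_J\le\ell_{n(J)}<\cE$ for small $T$.

Call a site \emph{slow} if $\beta_n\ell_n\ge\cE$. The slow sites belong to $\Sigma_J$ and have level less than $M$. In $\omega^{M,b}$ the other sites stay at their heights, by Lemma \ref{lem:confine}. So \eqref{Gbounds} applies to them, as it does in $\Sigma_J$. In both systems they contribute $O(\cE)$ to $a$, and $O(h_n\cE)$ to the stream function on a slow disc of level $n$.

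As long as $\int_0^t|a|\le3\cE$, the motion of the slow sites in $\omega^{M,b}$ is therefore tame, by \eqref{internal}. We have $\int_0^T|A_*'|\le2\cE$ and $|g_J-A_*'|\le C\cE$. So Lemma \ref{lem:tame}(b), with $f^i=|g_J|+C\cE$, and Lemma \ref{lem:induction} give $|a-A_*'|\le C\cE$. For small $T$ this improves the assumption on $\int|a|$, so the estimate holds on $[0,T]$. We conclude with $|\dot A-a|\le C|A|$.
\end{proof}

In particular, for small times,
\begin{equation}\label{Wbound}
|W|^\alpha\le C_0e^{-\nu s(t)}+Ch_M^\alpha .
\end{equation}
Furthermore, in the range $e^{-\kappa s}\ge\ell_M$, the function $e^{\kappa s}A-\sin\pi s$ and its derivative in $s$ are small for large $s$. So $A$ has exactly one zero near each $T_m$ in this range, and no others.

From now on $T_m$ denotes this zero. For the earlier times, at which $S_n\le C$ for all $n\le M$, we keep the old $T_m$. The numbers $\Delta_m$ are unchanged. We call $(T_{m+1},T_m)$ \emph{phase $m$}; apart from those earlier times, $A$ has the sign $\iota_m$ there. We apply the kick at $t_M=T_{M+1}$, which is determined by the solution before the kick.

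\subsection*{The chain}

At a given time, packet $n$ shares its range of $p_\iota$ with exactly one other packet $n'$. We have $n'=n-1$ if $\iota=\iota_n$, and $n'=n+1$ otherwise. All other packets satisfy \eqref{apart}. Let $d_m(t)$ be the maximum of $|p_\iota(t)-p_\iota(0)|$ over packet $m$, and put $\psi_{M+1}=0$.

\begin{lem}\label{lem:reduced}
Let $n\le M$ be large and $t\le T_{n-1}$. A particle of packet $n$ satisfies
\[
k_n\dot p_\iota=O(e^{-n/2}),\qquad k_n\dot p_{-\iota}=V_n+V_{n'}+O(e^{-n/2}),
\]
where $V_m=-c_*k_nw_2^{-\alpha}|w|^\alpha\pa_1\psi_m(w)$. For $m\in\{n,n'\}$ we have $|V_m|\le C/\Delta_n$ and
\begin{equation}\label{Vlog}
|V_m|\le\frac{Cn}{\Delta_n}\,\frac{S_nd_m}{\ell_n}+Ce^{-n/2}.
\end{equation}
If $n'=n+1$, then also
\begin{equation}\label{Vchain}
|V_{n+1}|\le\frac{C_0\kappa}{\Delta_{n+1}}\,\frac{|W|^\alpha d_{n+1}}{h_n}+Ce^{-n/2}.
\end{equation}
\end{lem}

\begin{proof}
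By \eqref{speed}, \eqref{Wbound} and $\nu\ge10$, every packet $m$ satisfies
\begin{equation}\label{apriori}
|p_\pm(t)-p_\pm(0)|\le C\ell_me^{-0.9\min(m,n)} .
\end{equation}

Let $m\ne n,n'$. In the integral of $\varphi$ against packet $m$ we replace $p'(t)$ by $p'(0)$, and then integrate by parts in \eqref{packet}. By \eqref{far} and \eqref{apriori}, the corresponding term of \eqref{speed} improves by the factor $Ce^{-0.9\min(m,n)}$. The sum of these terms is $O(\ell_ne^{-1.7n})$. The same bound holds for the contribution of $\psi^*$, and, by the same argument, for $\pa_2\psi_m(W)$ with $m\in\{n,n'\}$.

Now let $m\in\{n,n'\}$ and $\epsilon=S_nd_m/\ell_n+e^{-0.9n}$. We claim that
\begin{equation}\label{near}
|\nabla\psi_m(w)|\le Cn\epsilon\,\mu_n\ell_n/S_n .
\end{equation}
By \eqref{trivial} we may assume $\epsilon\le1$. Cut off $E(w,\cdot)$ smoothly at distance $\epsilon h_n$ from $w$. In units of $\mu_n\ell_n/S_n$ this costs $C\epsilon$. The gradient of the remaining kernel is at most $C(|w-w'|+\epsilon h_n)^{-2}$, and its integral over the strip is $O(n)$.

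By Lemma \ref{lem:geom}(1) and \eqref{apriori}, replacing $p'(t)$ by $p'(0)$ moves $w'$ by at most $C\epsilon h_n$. This costs $Cn\epsilon$. We then integrate by parts in the variable $p_{-\iota}'$, for which $|\pa w'/\pa p'_{-\iota}|\le Ch_n/\ell_n$. This leaves $Cne^{-n}$, and \eqref{near} follows.

Since $k_n\mu_n\ell_n\approx1/\Delta_n$, all assertions except \eqref{Vchain} now follow from \eqref{pdot}, \eqref{trivial}, \eqref{apriori}, \eqref{near} and Lemma \ref{lem:geom}(1).

If $S_n\le e^{n/4}$, then \eqref{Vchain} follows from \eqref{Vlog} and \eqref{apriori}. Otherwise $|w|$ and $|w'|$ equal $|W|(1+o(1))$, and $|\pa w_1'/\pa p_\iota'|=|W|^\alpha(1+o(1))$. We repeat the argument without a cutoff. Every error is $O(e^{-n/2})$, except the one due to the change of $w_1'$ with $p'_\iota$, which is at most $2|W|^\alpha d_{n+1}$. Since $|\pa_u\cG|\le C_0h_{n+1}(|u|+h_n)^{-3}$, it contributes at most
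\[
C_0\,k_nh_n^{-\alpha}\gamma_{n+1}\,h_{n+1}h_n^{-2}\,|W|^\alpha d_{n+1}.
\]
Now we use \eqref{gamma} and $\cI(1,1)\ge q/(C_0\kappa)$.
\end{proof}

We denote by $\X(t),\Y(t)$ the coordinates $p_{\iota_n},p_{\iota_{n+1}}$ of the particle of packet $n$ which starts at $(\X,\Y)$. The next lemma shows that nothing happens to packet $n$ before phase $n+1$.

\begin{lem}\label{lem:quiet}
For large $n\le M$ and $t\le T_{n+2}$, we have $k_n\big(|\X(t)-\X|+|\Y(t)-\Y|\big)\le Ce^{-cn}$ on packet $n$.
\end{lem}

\begin{proof}
Let $X_n(i)$ and $Y_n(i)$ be the suprema of $k_n|\X(t)-\X|$ and $k_{n+1}|\Y(t)-\Y|$ over packet $n$ and $t\le T_{n+i}$. Phase $n+i$ has length at most $2\Delta_{n+1}$, and $S_n\le C(1+e^{n-\nu i})$ in it. We integrate Lemma \ref{lem:reduced} over this phase, using \eqref{Wbound} and \eqref{apriori}. The following inequalities hold up to $O(e^{-n/3})$. For even $i\ge2$,
\[
X_n(i)\le X_n(i+1),\qquad
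Y_n(i)\le Y_n(i+1)+Cne^{-\nu i}\big(X_n(i+1)+Y_{n-1}(i+2)\big).
\]
For odd $i\ge3$,
\[
Y_n(i)\le Y_n(i+1),\qquad
X_n(i)\le X_n(i+1)+Cne^{-\nu i}Y_n(i+1)+\epsilon_iX_{n+1}(i),
\]
where $\epsilon_i=C_0\kappa^{1/(1-\alpha)}e^{-\nu(i-1)}$ and $X_{M+1}=0$. In phases where the sign of $A$ is not known we have $S_n\le C$, so the inequalities hold there too. Our last condition on $\kappa$ is
\begin{equation}\label{kappa}
C_0\kappa^{1/(1-\alpha)}e^{-2\nu}\le1/2 .
\end{equation}

Fix a large $\bar n\le M$. Let $\mathsf X_i$ and $\mathsf Y_i$ be the maxima of $e^{-|n-\bar n|/4}X_n(i)$ and $e^{-|n-\bar n|/4}Y_n(i)$ over $\bar n/2\le n\le\min(3\bar n,M)$. By \eqref{apriori} we have $X_n,Y_n\le Ce^{n/10}$. So the two packets adjacent to this range contribute $O(e^{-\bar n/20})$ after weighting.

Since $e^{1/4}\epsilon_i\le\frac23e^{-\nu(i-3)}$, the term with $X_{n+1}(i)$ can be absorbed on the left. Hence $z_i=\max(\mathsf X_i,\mathsf Y_i)$ satisfies
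\[
z_i\le(1+C\bar ne^{-\nu i})\big(z_{i+1}+Ce^{-\bar n/20}\big)\qquad(i\ge2).
\]
For $i\ge\bar n$ we have $S_n\le C$ throughout the range, so $z_{\bar n}\le Ce^{-\bar n/4}$ by \eqref{Vlog} and \eqref{apriori}. The product of all the factors $1+C\bar ne^{-\nu i}$ is at most $\exp(C\log^2\bar n)$. Therefore $z_2\le Ce^{-c\bar n}$.
\end{proof}

In phase $n+1$, packet $n+1$ passes its state to packet $n$. Below, $o(1)$ refers to $n\to\infty$, uniformly in $M\ge n$.

\begin{lem}\label{lem:transfer}
For large $n\le M$ there are real valued functions $\phi_n(\X,\Y)$, with $|\phi_n|+\ell_n|\pa_\X\phi_n|\le C$ and $\phi_M=b\sin(k_{M+1}\Y)$, such that
\begin{equation}\label{shift}
k_n(\X(t)-\X)=\phi_n(\X,\Y)+o(1)\qquad\text{on packet $n$ throughout phase $n$.}
\end{equation}
Put
\[
Z_n(\X)=\int\chi_0\Big(\frac\Y{\ell_{n+1}}\Big)e^{-i\phi_n(\X,\Y)-2ik_{n+1}\Y}\,\frac{d\Y}{\ell_{n+1}} .
\]
Then, for large $n<M$, we have on packet $n$
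\begin{equation}\label{transfer}
\Big|\phi_n(\X,\Y)-\iota_{n+1}\Gamma\,\Im\big(e^{ik_{n+1}\Y}Z_{n+1}(\Y)\big)\Big|\le\ve_0 .
\end{equation}
\end{lem}

\begin{proof}
By Lemmas \ref{lem:reduced} and \ref{lem:quiet}, we have $k_n(\Y(t)-\Y)=O(e^{-cn})$ throughout phase $n+1$. So, by \eqref{Vlog}, the integral of $V_n$ over this phase is $o(1)$. In phase $n$, $k_n\X(t)$ is constant up to $o(1)$. Thus, for $n<M$, the left side of \eqref{shift} is the integral of $V_{n+1}$ over phase $n+1$, up to $o(1)$. In particular it is bounded. For $n=M$ only the kick remains, and this gives $\phi_M$.

Let $n<M$, and mark the particles of packet $n+1$ by primes. Let $v$ and $v'$ denote initial heights $w_2$. We define
\[
\phi_n=-\iota_{n+1}c_*k_nv^{-\alpha}\int_{T_{n+2}}^{T_{n+1}}\mathcal N\,dt,\qquad
\mathcal N=\int|W|^\alpha\cG\big(|W|^\alpha(\Y-\X'(t)),v,v'\big)\,\omega_{n+1}\,dx' .
\]
Here $|W|^\alpha|\X'(t)-\X'|\le Ch_n$ and $|\cG|+h_n|\nabla\cG|\le Ch_n^2(|u|+h_n)^{-3}$. Since $\phi_n$ depends on $\X$ only through $v$, the bounds on $\phi_n$ follow.

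Write $s(t)=n+1+u$. The rates are $O(1/\Delta_n)$, so the times with $u$ near $0$ or $1$ contribute arbitrarily little. For $u$ in a compact subset of $(0,1)$, Lemma \ref{lem:clock} gives $S_n\to\infty$ and $k_{n+1}h_n|W|^{-\alpha}\to\Lambda(u)$. Then Lemma \ref{lem:geom}(2) and \eqref{apriori} show that
\[
|w|^\alpha\pa_1\psi_{n+1}(w)=\iota_{n+1}\mathcal N+o(\gamma_{n+1}).
\]
This proves \eqref{shift}.

Next we insert \eqref{shift} for packet $n+1$ into $\mathcal N$. The kernel concentrates on $|\X'-\Y|=O(1/k_n)=o(\ell_n)$. So we may replace $\X'$ by $\Y$ in $\chi$, $v'$ and $\phi_{n+1}$, and then $\chi=1$. By \eqref{fourier}, up to $o(\gamma_{n+1})$, $\mathcal N$ equals
\[
-\gamma_{n+1}\int\chi_0\Big(\frac{\Y'}{\ell_{n+2}}\Big)
\sin\big(k_{n+1}\Y-\phi_{n+1}(\Y,\Y')-2k_{n+2}\Y'\big)\,
e^{-\Lambda v/h_n}\sinh\frac{\Lambda v'}{h_n}\,\frac{d\Y'}{\ell_{n+2}} .
\]
We integrate in time, using $|dt|=\Delta_{n+1}(1+o(1))\,du$. By \eqref{gamma} and \eqref{delta}, the left side of \eqref{transfer} is at most $\ve_0/2+o(1)$.
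\end{proof}

\section{Proof of Theorems \ref{thm:obtuse} and \ref{thm:reentrant}}

\begin{proof}[Proof of Theorem \ref{thm:obtuse}]
We first show that the chain remembers the kick. Put $b_n=\Gamma|Z_n(\ell_n)|$. By \eqref{transfer}, $\phi_n$ varies with $\X$ by at most $2\ve_0$. Hence
\begin{equation}\label{Zconst}
|Z_n(\X)-Z_n(\ell_n)|\le2\ve_0 .
\end{equation}
This also holds for $n=M$. Using \eqref{Zconst} for $n+1$ in \eqref{transfer}, we find a real constant $\vt_n$ with
\[
|\phi_n-b_{n+1}\sin(k_{n+1}\Y+\vt_n)|\le(1+2\Gamma)\ve_0 .
\]
The mean of $e^{-ib'\sin(u+\vt_n)-2iu}$ over a period has modulus $|J_2(b')|$, and $k_{n+1}\ell_{n+1}\to\infty$. So there is $n_1$, independent of $M$, such that
\[
|b_n-F(b_{n+1})|\le5\Gamma^2\ve_0\qquad(n_1\le n\le M),
\]
where $b_{M+1}=b$. By \eqref{stable} and downward induction, $|b_n-b|\le10\Gamma^2\ve_0\le b_*/8$ for these $n$.

The number $b_n$ can be read off from the vorticity. Define $t_n^*$ by $s(t_n^*)=n+1/2$, and put
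\[
\mathcal O_n(\omega)=\frac{2\Gamma}{\gamma_n\ell_n\int\chi}
\left|\int_{\{h_n/2\le w_2\le2h_n\}}\omega(x,t_n^*)\,e^{-ik_n\xi_{\iota_n}}dx\right| ,
\]
the integral being taken near the corner. Only packet $n$ meets this strip, and on it $\xi_{\iota_n}=\X(t)+\iota_nA(t)$. We insert \eqref{packet} and \eqref{shift}, and write the cosine as a sum of two exponentials. The term containing $e^{-2ik_n\X}$ is $o(1)$, by an integration by parts in $\X$. The other term is an average of $Z_n$. Increasing $n_1$ if necessary, we get from \eqref{Zconst}
\begin{equation}\label{observable}
|\mathcal O_n(\omega^{M,b})-b|\le b_*/4\qquad(n_1\le n\le M).
\end{equation}

Now let $M\to\infty$. By Lemma \ref{lem:confine}, each site stays in a fixed compact subset of $\Omega$ on $[0,T_*]$. The velocities are uniformly log-Lipschitz on such a set. So the vorticities of this site are equicontinuous in $(x,t)$. The amplitudes of the sites tend to zero as the level increases. Hence, along a subsequence, $\omega^{M,b}$ converges uniformly on $\overline\Omega\times[0,T_*]$ to a continuous function $\omega^b$. The velocities converge in $L^\infty(0,T_*;L^2(\Omega))$.

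The initial data tend to $\omega_0$, and the kick changes the vorticity by $O(\mu_M)$. So $\omega^0$ and $\omega^{b_*}$ are both weak solutions of \eqref{euler} on $[0,T_*]$ with datum $\omega_0$. By \cite{GL}, every bounded vorticity in a bounded simply connected domain is the datum of a Yudovich solution. We use this to continue both solutions beyond $T_*$. By \eqref{observable},
\[
\mathcal O_n(\omega^0)\le b_*/4,\qquad \mathcal O_n(\omega^{b_*})\ge3b_*/4\qquad(n\ge n_1).
\]
Thus the two solutions differ at every time $t_n^*$ with $n\ge n_1$. The size and the support of $\omega_0$ are made small by increasing $j_0$ and $n_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polygon}]
If all angles are at most $\pi/2$, Yudovich solutions are unique for all bounded data by \cite[Theorem 1.1]{LMW}; see also \cite{DT}. Otherwise Theorem \ref{thm:obtuse} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reentrant}]
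We use an odd reflection, as in \cite{IMY}. Let $\Omega^+$ be the part of $\Omega$ on one side of the line of symmetry. A symmetric Riemann map sends $\Omega^+$ onto a half-disc, so it is a simply connected domain. It has a corner of angle $\theta/2\in(\pi/2,\pi)$ at $x_0$.

Construct $\omega^{M,b}$ in $\Omega^+$. The odd extension of its stream function solves the Dirichlet problem in $\Omega$. So, apart from the kick, the odd extension of $\omega^{M,b}$ is a classical solution in $\Omega$. We pass to the limit and continue beyond $T_*$ as before.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN1} S. Agrawal and A. R. Nahmod, \emph{Uniqueness of the 2D Euler equation on a corner domain with non-constant vorticity around the corner}, Nonlinearity \textbf{35} (2022).

\bibitem{AN2} S. Agrawal and A. R. Nahmod, \emph{Uniqueness of the 2D Euler equation on rough domains}, J. Eur. Math. Soc. (2025), arXiv:2308.12926.

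\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Rational Mech. Anal. \textbf{127} (1994).

\bibitem{BDT} C. Bardos, F. Di Plinio and R. Temam, \emph{The Euler equations in planar nonsmooth convex domains}, J. Math. Anal. Appl. \textbf{407} (2013).

\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem{BL} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. \textbf{201} (2015).

\bibitem{Ch} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{Co} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II}, arXiv:2610.30655, arXiv:2611.10211.

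\bibitem{DM} Y. Deng and N. Masmoudi, \emph{Long-time instability of the Couette flow in low Gevrey spaces}, Comm. Pure Appl. Math. \textbf{76} (2023).

\bibitem{DT} F. Di Plinio and R. Temam, \emph{Grisvard's shift theorem near $L^\infty$ and Yudovich theory on polygonal domains}, SIAM J. Math. Anal. \textbf{47} (2015).

\bibitem{GL} D. G\'erard-Varet and C. Lacave, \emph{The two-dimensional Euler equations on singular domains}, Arch. Ration. Mech. Anal. \textbf{209} (2013).

\bibitem{HZ} Z. Han and A. Zlato\v s, \emph{Euler equations on general planar domains}, Ann. PDE \textbf{7} (2021).

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{IMY} T. Itoh, H. Miura and T. Yoneda, \emph{The growth of the vorticity gradient for the two-dimensional Euler flows on domains with corners}, arXiv:1602.00815.

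\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. \textbf{180} (2014).

\bibitem{L} C. Lacave, \emph{Uniqueness for two-dimensional incompressible ideal flow on singular domains}, SIAM J. Math. Anal. \textbf{47} (2015).

\bibitem{LMW} C. Lacave, E. Miot and C. Wang, \emph{Uniqueness for the two-dimensional Euler equations on domains with corners}, Indiana Univ. Math. J. \textbf{63} (2014).

\bibitem{LZ} C. Lacave and A. Zlato\v s, \emph{The Euler equations in planar domains with corners}, Arch. Ration. Mech. Anal. \textbf{234} (2019).

\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{Se} P. Serfati, \emph{\'Equation d'Euler et holomorphies \`a faible r\'egularit\'e spatiale}, C. R. Acad. Sci. Paris S\'er. I \textbf{320} (1995), 175--180.

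\bibitem{Sh} A. Shnirelman, \emph{On the analyticity of particle trajectories in the ideal incompressible fluid}, arXiv:1205.5837.

\bibitem{T} M. E. Taylor, \emph{Incompressible fluid flows on rough domains}, in: Semigroups of Operators: Theory and Applications, Birkh\"auser, 2000.

\bibitem{V} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}, arXiv:1805.09426, arXiv:1805.09440.

\bibitem{Y} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963).

\end{thebibliography}

\end{document}
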